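\documentclass[12pt,reqno]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exm}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathcal T}
\newcommand{\Po}{\mathrm{Po}}

\title{\bf On zero throughput and transience for backoff and acknowledgement-based protocols}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Backoff protocols with Poisson arrivals are known not to be positive recurrent. This leaves open whether they can be null recurrent, and whether they can deliver almost all of their traffic. We prove that every backoff protocol has throughput zero at every positive arrival rate, and that its Markov chain is geometrically transient. Thus the capacity of backoff protocols is $0$, where the previous upper bound was $0.42$. The proof goes through a general criterion, which also covers all window protocols. For an arbitrary acknowledgement-based protocol, we prove algebraic transience of every order at every positive arrival rate.
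\end{abstract}

\section{Introduction}

The long-term behaviour of random access protocols has been studied for four decades. Kelly \cite{K} considered users who share a channel and learn only whether their own transmissions succeed. Kelly and MacPhee \cite{KM} determined when only finitely many packets get through, as happens for ALOHA and polynomial backoff. Aldous \cite{A} proved that binary exponential backoff has success rate zero however small the arrival rate $\lambda$ is, and he expected instability for all backoff protocols. Later Goldberg, Jerrum, Kannan and Paterson \cite{GJKP} obtained general results for large $\lambda$. They also bounded the \emph{capacity}, the largest arrival rate that the long-run success rate can match. Goldberg and Lapinskas \cite{GL1} proved transience at all rates for a large class of backoff protocols with at most exponential waiting times, and recently \cite{GL2} they excluded positive recurrence for all backoff protocols. The results which hold for whole classes of protocols are the following.

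\begin{thm}[\cite{GJKP,GL2}]
$(1)$ No backoff protocol is positive recurrent for any $\lambda>0$.

$(2)$ Every backoff protocol has capacity at most $0.42$, and is transient for $\lambda\geq0.42$.

$(3)$ Every acknowledgement-based protocol has capacity at most $0.531$, and is transient for $\lambda\geq 0.531$.
\end{thm}

However, a system which is not positive recurrent may still empty infinitely often, and even a transient system may deliver all but a vanishing fraction of its packets. Whether every backoff protocol is transient at every rate is the first open question in \cite{GL2}. Our goal is to settle this question and the capacity problem for backoff protocols. We take the point of view of Mao and Song \cite{MS}, who grade transience by the geometric or algebraic weights that the return probabilities can carry.

We first describe the model. Time is divided into slots $t\in\Z_+$, and all intervals are intervals of integers. The numbers of packets born in the slots are independent Poisson variables with mean $\lambda>0$. An \emph{acknowledgement-based protocol} is the law of an infinite random set
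$$\T=\{T_0<T_1<\cdots\}\subset\Z_+,$$
called the \emph{schedule}. Each packet has an independent schedule. A packet born at $a$ transmits in the slots $a+T_0,a+T_1,\ldots$ until it is the only packet transmitting. It is then delivered and leaves. A deterministic initial delay merely shifts time, so we assume that $\P\{T_0=0\}>0$. A \emph{backoff protocol} is one whose waiting times are independent and geometric; see Example \ref{backoff}.

Let $\Phi_t$ list the ages and past attempts of the packets waiting at the start of slot $t$. This is a countable Markov chain, with kernel $P$ say. Denote by $Q_t$ the number of waiting packets, by $N_t$ the number of deliveries in $[0,t)$, and by $A_K$ the set of states with at most $K$ waiting packets. We say that $\Phi$ is \emph{geometrically transient} if for some $\kappa>1$,
\begin{equation}\label{geo}
\sup_x\sum_{n\geq1}\kappa^nP^n(x,A_K)<\infty,\qquad K\geq0,
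\end{equation}
and \emph{$\ell$-transient} if the same holds with $n^\ell$ in place of $\kappa^n$. For irreducible chains these properties imply those of the same names in \cite{MS}.

We prove two results, both for every $\lambda>0$. First, every backoff protocol is geometrically transient and satisfies
\begin{equation}\label{zero}
N_t/t\rightarrow0\quad\mbox{and}\quad Q_t/t\rightarrow\lambda\qquad\mbox{a.s.}
\end{equation}
(Theorem \ref{thmback}). Second, every acknowledgement-based protocol is $\ell$-transient for all $\ell$ (Theorem \ref{thmalg}). We do not know whether \eqref{zero} holds for every acknowledgement-based protocol.

To prove \eqref{zero}, we add so much external noise that successes are obviously rare, and then remove the noise in fixed steps. At each step, packets with long waiting times replace the noise removed. Over a time scale $L$, a stock of such packets appears with probability $e^{-o(L)}$ and is lost with probability at most $e^{-\alpha L}$. A drift condition then shows that the stock is nearly always present. Externally jammed channels go back to \cite{A}, and slow packets serve as a reservoir of noise in \cite{GL2}. The induction is similar in spirit to Schonmann's induction on the dimension in bootstrap percolation \cite{S}.

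Section \ref{secgeo} gives a criterion for geometric transience and zero throughput. Section \ref{secalg} treats algebraic transience for arbitrary protocols. In Section \ref{secapp} we verify the criterion for all backoff protocols and all window protocols.

\section{Geometric transience}\label{secgeo}

Our criterion involves two classes of schedules. Write $\sigma_s=\min(\T\cap[s,\infty))$.

\begin{defn}
A protocol is \emph{fast} if $\E|\T\cap[0,t]|/\log t\rightarrow\infty$. It is \emph{spread out} if there are $c>0$, an integer $r\geq2$ and infinitely many integers $L\geq1$ such that, for $s=(r-1)L$, the following holds with probability at least $c$:
\begin{equation}\label{spread}
\P\{\sigma_s=n\mid\T\cap[0,s)\}\geq c/L\quad\mbox{for all }n\in[s,s+2L).
\end{equation}
\end{defn}

\begin{thm}\label{thmgeo}
Suppose that the protocol is fast or spread out, and let $\lambda>0$. Then for every $\delta>0$ there are $C<\infty$ and $\rho<1$ such that
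\begin{equation}\label{ld}
\sup_x\P_x\{N_t\geq\delta t\}\leq C\rho^t,\qquad t\geq1.
\end{equation}
Consequently \eqref{zero} holds, and $\Phi$ is geometrically transient.
\end{thm}

\begin{rem}
Let $o$ be the empty state and $\tau$ the first return time to $o$. By the renewal equation, \eqref{geo} gives $\E_o[\kappa^\tau1_{\{\tau<\infty\}}]<1$, which is the return time form of geometric transience in \cite{MS}. So the busy periods which do end have an exponential tail, however long the waiting times of the protocol are.
\end{rem}

The proof rests on three lemmas. We allow some slots to be \emph{blocked}, meaning that every transmission in them fails. A \emph{hole} is an unblocked slot with at most one transmission. Thus a packet leaves at the first hole among its scheduled slots, and each hole delivers at most one packet.

\begin{lem}\label{compare}
Consider two systems. Suppose that every packet of the first is a packet of the second, with the same birth time and schedule, and that no blocked slot of the first is a hole of the second. Then every hole of the second is a hole of the first.
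\end{lem}

\begin{proof}
Assume this for the slots before $t$. A packet transmitting at $t$ in the first system has met no hole of the first system, hence none of the second. So it transmits at $t$ in the second system too. If $t$ is a hole of the second system, then in the first it is unblocked and has at most one transmission.
\end{proof}

Colour the packets red or blue by fair coins, and set $\mu=\lambda/2$. The two colours form independent Poisson processes of pairs (birth time, schedule). Call an interval $I$ \emph{saturated} if each of its slots is scheduled by at least two red packets born in $I$. Let $\pi_B$ be the probability of this event when $|I|=B$. We write $\Po(y)$ for a Poisson variable with mean $y$.

\begin{lem}\label{sat}
A saturated interval contains no hole, whatever other packets are present. Moreover, $\pi_B>0$ and $B^{-1}\log\pi_B\rightarrow0$ as $B\rightarrow\infty$.
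\end{lem}

\begin{proof}
No packet born in $I$ leaves before the first hole of $I$. If $I$ is saturated, that hole would carry two transmissions, which is impossible. Next, put
$$g(u)=\P\{\Po(\mu\,\E|\T\cap[0,u]|)\leq1\}.$$
This is the probability that slot $u$ is scheduled by fewer than two red packets born in $[0,u]$. Increasing events of a Poisson process are positively correlated (the Harris--FKG inequality, see \cite{LP}), so $\pi_B\geq\prod_{u<B}(1-g(u))$. Finally, $g(u)<1$ for all $u$, and $g(u)\rightarrow0$ because $\T$ is infinite.
\end{proof}

For $\theta\in[0,1]$, the \emph{$\theta$-channel} has each slot blocked independently with probability $1-\theta$. For an interval $I$, let $Z_\theta(I)$ be the number of holes in $I$ when the $\theta$-channel is used only by the packets born in $I$. By Lemma \ref{compare}, $Z_\theta$ is subadditive over adjacent intervals. Hence
\begin{equation}\label{z}
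z(\theta):=\lim_{B\rightarrow\infty}\frac{\E Z_\theta([0,B))}{B}=\inf_{B\geq1}\frac{\E Z_\theta([0,B))}{B}\leq\theta .
\end{equation}
The next lemma removes a fixed amount of noise without increasing the density of holes.

\begin{lem}\label{step}
Suppose that the protocol is spread out. There are $q\in(0,1)$ and $\delta_0>0$ such that, for every $\theta\in[0,1]$,
$$z((1-q)\theta)<\delta_0\quad\Longrightarrow\quad z(\theta)\leq z((1-q)\theta).$$
\end{lem}

\begin{proof}
Set $b=\lambda c^2/3$, $q=\P\{\Po(b/2)\geq2\}$, $\delta_0=b/r$ and $\theta'=(1-q)\theta$. Let $z(\theta')<\delta<\delta_0$, and fix $B$ with
\begin{equation}\label{B}
\E Z_{\theta'}([0,B))<\delta B.
\end{equation}
It suffices to show that $z(\theta)\leq\delta$. Take a large $L$ as in \eqref{spread}. Run the $\theta$-channel from the empty state, and cut time into cells $I_n=[nL,(n+1)L)$.

(a) We first mark some packets. For a packet born at $a\in I_n$, we have $I_{n+r}-a\subset[s,s+2L)$. When \eqref{spread} holds, the conditional law of $a+\sigma_s$ is therefore a mixture in which the uniform law on $I_{n+r}$ has weight $c$. Sample from this mixture, and \emph{mark} the packet if the uniform component is used. Packets are marked independently, each with probability at least $c^2$.

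Let $\mathcal F_n$ record the blocked slots before $nL$ and, for each packet born before $nL$, its birth time, colour, mark and scheduled slots before $nL$. A marked packet born in $I_{n-r}$ makes all its attempts of age less than $s$ before $nL$. Given $\mathcal F_n$, the next scheduled slots of these packets are independent and uniform on $I_n$.

Call a cell \emph{good} if it contains at most $\delta L$ holes and at least $2bL$ marked packets are born in it. The number of marked births in a cell is Poisson with mean at least $3bL$, so the second requirement fails with probability exponentially small in $L$. Let $X_n$ be the number of consecutive good cells immediately before $I_n$, truncated at $r$.

(b) We claim that for some $\alpha>0$ independent of $L$, and all large $L$,
\begin{equation}\label{keep}
\P\{I_n\mbox{ is not good}\mid\mathcal F_n\}\leq e^{-\alpha L}\quad\mbox{on }\{X_n=r\}.
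\end{equation}
Indeed, on this event the last $r$ cells delivered at most $r\delta L\leq bL$ packets. So at least $bL$ marked packets born in $I_{n-r}$ are still waiting. List their next transmission slots, and extend the list by auxiliary variables to an i.i.d.\ uniform sequence $U_1,U_2,\ldots$ in $I_n$. Let $J$ be an independent $\Po(bL/2)$ variable. Each slot of $I_n$ occurs at least twice among $U_1,\ldots,U_J$ with probability $q$, independently of the other slots. Blocking these slots as well produces a $\theta'$-channel on $I_n$, independent of $\mathcal F_n$ and of the packets born in $I_n$.

If $J\leq bL$, the newly blocked slots are not holes of the actual system. By Lemma \ref{compare}, the number of actual holes in $I_n$ is then at most $B$ plus a sum of $\lfloor L/B\rfloor$ independent copies of $Z_{\theta'}([0,B))$. Now \eqref{keep} follows from \eqref{B}, Hoeffding's inequality and the Poisson tail bounds.

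(c) By Lemma \ref{sat}, for large $L$ and any past,
$$\P\{I_n\mbox{ is good}\mid\mathcal F_n\}\geq\pi_L/2=:p.$$
Define $V(i)=\sum_{j=i+1}^{r}p^{-j}$ for $0\leq i\leq r$. Then $V$ is decreasing, $V(r)=0$, and $pV(i+1)+(1-p)V(0)=V(i)-1$ for $i<r$. Together with \eqref{keep}, this gives the drift condition
$$\E[V(X_{n+1})\mid\mathcal F_n]\leq V(X_n)-1_{\{X_n<r\}}+e^{-\alpha L}V(0).$$
Taking expectations and summing,
$$\limsup_{n\rightarrow\infty}\frac1n\sum_{i<n}\P\{X_i<r\}\leq e^{-\alpha L}V(0).$$
If $I_i$ is not good, then $X_{i+1}=0$. Therefore
$$z(\theta)\leq\delta+re^{-\alpha L}(2/\pi_L)^r.$$
The last term tends to $0$ as $L\rightarrow\infty$, by Lemma \ref{sat}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmgeo}]
We show first that $z(1)=0$. Suppose that the protocol is spread out. If $(1-q)^n<\delta_0$, then \eqref{z} and $n$ applications of Lemma \ref{step} give $z(1)\leq z((1-q)^n)\leq(1-q)^n$. Let $n\rightarrow\infty$.

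For a fast protocol we argue as in \cite{KM}. The sequence $g(u)$ is now summable. Given $B$, let $[a,a+B)$ be the first saturated interval of length $B$. It exists a.s.\ and is independent of the blue packets. With probability at least $1-\sum_{u\geq B}g(u)$, every slot from $a+B$ on is scheduled by two blue packets born at or after $a$. In that case there is no hole from $a$ on. Since $B$ is arbitrary, there are a.s.\ finitely many holes, and $z(1)=0$.

Now choose $B$ with $\E Z_1([0,B))<\delta B/2$. By Lemma \ref{compare}, for every initial state,
$$N_t\leq\sum_{0\leq i<t/B}Z_1([iB,(i+1)B)).$$
The summands are i.i.d.\ and bounded, so \eqref{ld} follows from Hoeffding's inequality. The Borel--Cantelli lemma and the law of large numbers for the births give \eqref{zero}. Finally, let $t>4K/\lambda$. If $Q_t\leq K$, then either $N_t\geq\lambda t/4$ or fewer than $\lambda t/2$ packets were born in $[0,t)$. Both events are exponentially unlikely, which gives \eqref{geo}.
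\end{proof}

\section{Algebraic transience}\label{secalg}

In this section the schedule is arbitrary. It may be deterministic, and its waiting times may depend on each other in any way.

\begin{thm}\label{thmalg}
For every acknowledgement-based protocol, every $\lambda>0$ and every integer $\ell\geq1$,
\begin{equation}\label{alg}
\sup_x\P_x\{Q_t\leq\ell\log t\}\leq t^{-\ell}\quad\mbox{for all large }t.
\end{equation}
Consequently $\Phi$ is $\ell$-transient for every $\ell$, and $Q_t/\log t\rightarrow\infty$ a.s.
\end{thm}

The proof is a dichotomy. Either every small set of slots is entered by many packets, and then holes cannot sustain each other, or the schedule is covered by few intervals, and then many packets survive by chance. We need four lemmas, and will use the bound
\begin{equation}\label{po}
\P\{\Po(y)\leq n\}\leq e^n\,\E e^{-\Po(y)}\leq e^{n-y/2}.
\end{equation}

\begin{lem}\label{survive}
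Let $1\leq s\leq t$ and $n,B\geq1$. Suppose that, with probability at least $1/2$, the set $\T\cap[0,s)$ can be covered by at most $n$ intervals of length $B$. Then, with $y=s\pi_B^{2n}/2$,
$$\P_x\{Q_t\leq\mu y/8\}\leq e^{-\mu y/8}+\exp\Big(-\frac{y^2}{8n^2Bs}\Big).$$
\end{lem}

\begin{proof}
Cut time into blocks of length $B$. They are saturated independently. Call a blue packet a \emph{candidate} if it is born at some $a\in[t-s,t)$ and its schedule has the covering property. Then $a+(\T\cap[0,s))$ meets at most $2n$ blocks, and if these are all saturated, the packet is waiting at time $t$. Given the red packets, the number of such candidates is Poisson with some mean $\mu Y$, where $\E Y\geq y$.

Let $\mu d_i$ be the mean number of candidates for which $a+(\T\cap[0,s))$ meets the $i$-th block. Changing the status of that block changes $Y$ by at most $d_i$. Since $d_i\leq2nB$ and $\sum d_i\leq2ns$, the bounded differences inequality \cite{M} gives
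$$\P\{Y\leq y/2\}\leq\exp\Big(-\frac{2(y/2)^2}{\sum d_i^2}\Big)\leq\exp\Big(-\frac{y^2}{8n^2Bs}\Big).$$
On $\{Y>y/2\}$ apply \eqref{po}.
\end{proof}

Fix $\ell$. Choose $\gamma\in(0,1]$ with $\pi_1^{2\gamma}\geq2^{-1/8}$. Then choose an integer $A$ so large that, with $M=7A$ and $\beta=2M/\gamma$,
\begin{equation}\label{const}
\frac2A\log(e^2\beta A)\leq\frac\mu8,\qquad e^{-\mu A/8}\leq4^{-(3\ell+6)}.
\end{equation}
Below, ``large $m$'' means larger than a constant depending only on the protocol, $\lambda$ and $\ell$.

For integers $m,s\geq1$, let $S_{m,s}$ consist of the first $Mm$ elements of $\T\cap[0,s)$, or of all of them if there are fewer. For finite $H\subset\Z$, the difference set $H-S_{m,s}$ is the set of birth times from which this part of the schedule enters $H$. Its size counts each birth time once, at the first entrance.

\begin{defn}
The pair $(m,s)$ is \emph{expanding} if $\E|S_{m,s}|\geq\gamma m$, and $\E|H-S_{m,s}|\geq A|H|$ whenever $|H|\leq3m$.
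\end{defn}

We recall two facts on finite nonempty sets of integers; see \cite{TV}. Here $iU$ is the $i$-fold sumset of $U$. The Pl\"unnecke--Ruzsa inequality says that $|H-U|\leq K|H|$ implies $|iU-jU|\leq K^{i+j}|H|$. Ruzsa's covering lemma says that $|F+U|\leq K|U|$ implies $F\subset X+U-U$ for some set $X$ with $|X|\leq K$. Step (b) of the next proof is a finite form of the fact that infinite approximate subgroups of $\Z$ have bounded gaps; see Fish \cite{F}.

\begin{lem}\label{structure}
There is a constant $B^*$ with the following property. If $m$ is large and $(m,s)$ is not expanding, then the covering hypothesis of Lemma \ref{survive} holds with some $B\leq B^*$ and $n\in[1,Mm]$ such that $\pi_B^n\geq2^{-m/8}$.
\end{lem}

\begin{proof}
Write $S=S_{m,s}$, and note that $S=\T\cap[0,s)$ whenever $|S|<Mm$. If $\E|S|<\gamma m$, then Markov's inequality allows us to take $B=1$ and $n=2\gamma m$. So assume that $\E|S|\geq\gamma m$, and fix $H$ with $1\leq|H|\leq3m$ and $\E|H-S|<A|H|$.

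(a) We choose constants which do not depend on $m,s,H$. Put
$$\varepsilon=\frac{\gamma}{2M},\quad K_1=\frac{3A}{\varepsilon},\quad K=\Big\lceil\frac{6K_1^9}{\gamma}\Big\rceil,\quad K_2=3(K_1+2A)^5.$$
Take integers $b_j\geq j$ with $\P\{T_j\leq b_j\mbox{ for all }j\}\geq1-\varepsilon/3$. Set $h_0=0$. For $i=0,\ldots,K$, let $d_i=2b_{h_i+1}$, use Lemma \ref{sat} to choose $B_i$ with
\begin{equation}\label{Bi}
\pi_{B_i}^{K_2d_i/B_i}\geq2^{-1/8},
\end{equation}
and put $h_{i+1}=B_i+d_i>h_i$. Let $B^*=\max B_i$.

Since $|S|\leq Mm$, we have $\P\{|S|\geq\gamma m/2\}\geq\varepsilon$. Hence there is a realization of the schedule with $T_j\leq b_j$ for all $j$, for which the value $S_0$ of $S$ satisfies
$$|S_0|\geq\gamma m/2,\qquad|H-S_0|\leq K_1|H|.$$

(b) Let $G=2S_0-2S_0$. We show that for some $i\leq K$,
\begin{equation}\label{gaps}
[0,B_i)\subset G+[0,d_i).
\end{equation}
We have $|G+G+S_0|\leq3K_1^9m\leq K|S_0|$. So $G+G$ is covered by at most $K$ translates of $S_0-S_0$. Let $Y$ consist of one element of least absolute value from each translate. Then every $w\in G+G$ lies in $y+G$ for some $y\in Y$ with $|y|\leq|w|$. Among the $K+1$ disjoint intervals $(h_i,h_{i+1}]$, fix one which contains no $|y|$ with $y\in Y$.

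For large $m$ we have $|S_0|\geq h_i+2$, so $G$ contains $v=T_{h_i+1}-T_0$, and $h_i<v\leq d_i/2$. Let $w\in G\cap[0,B_i)$. Then $w+v\in G+G$ and $0<w+v\leq h_{i+1}$. It follows that $w+v=y+w'$ with $|y|\leq h_i$ and $w'\in G$, and so $w<w'<w+d_i$. Iterating from $w=0$ gives \eqref{gaps}.

(c) With probability at least $1/2$ we have $|H-S|\leq2A|H|$. On this event $|S|\leq6Am<Mm$, and $U=S\cup S_0$ satisfies $|H-U|\leq(K_1+2A)|H|$. By \eqref{gaps},
$$|S+[0,B_i)|\leq d_i|S+G|\leq d_i|3U-2U|\leq K_2d_im.$$
Cover $S$ from left to right by disjoint intervals $[w,w+B_i)$ with $w\in S$. Their number is at most $n=m\min\{M,K_2d_i/B_i\}$, and \eqref{Bi} completes the proof.
\end{proof}

We turn to the other side of the dichotomy. Fix an integer $D\geq1$ and put $s_m=2^mD$. For a blue packet $p$ born at $a$, let $p[m]=a+S_{m,s_m}$. This is an initial segment of its scheduled slots, and it increases with $m$. Let $\Pi_m(H)$ be the number of blue packets with $p[m]\cap H\neq\emptyset$. Two slots are \emph{$m$-linked} if both lie in $p[m+1]$ for some blue packet $p$.

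\begin{defn}
Let $m\geq6$ and $4^mD\leq u<4^{m+1}D$. We call $m=m(u)$ the \emph{level} of $u$. A \emph{cluster} at $u$ is a set $H\subset[0,u]$ such that
$$1\leq|H|\leq2m,\qquad \Pi_m(H)\leq|H|,$$
and $H\cup\{u\}$ is connected by $m$-links. The slot $u$ is \emph{weak} if it has a cluster, and \emph{bad} if it has a cluster with $|H|\geq m$.
\end{defn}

These events depend only on the blue packets born in $[u-R_m,u]$, where
\begin{equation}\label{range}
R_m=(2m+1)2^{m+1}D\leq4^mD/2.
\end{equation}

\begin{lem}\label{ancestors}
Let $m_0\geq6$ and $u_0=4^{m_0}D$. Suppose that $[0,u_0)$ contains no hole, and that no bad slot in $[u_0,t)$ is a hole. Then every hole in $[0,t)$ is weak, whatever other packets are present.
\end{lem}

\begin{proof}
Let $u<t$ be a hole. Call $v<u$ a \emph{parent} of $u$ if a blue packet $p$ with $u\in p[m(u)+1]$ was delivered at $v$. Then $v$ is a hole, $v\geq u_0$, and $v$ is $m(u)$-linked to $u$. Let $\mathcal A(u)$ consist of $u$, its parents, their parents, and so on.

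Suppose that a set $H$ of holes contains the parents of all its elements, and that all its levels are at least $m-1$. If $v\in p[m]\cap H$, then $p$ is delivered at $v$ or at a parent of $v$, hence in $H$. Each hole delivers at most one packet, so
\begin{equation}\label{hall}
\Pi_m(H)\leq|H|.
\end{equation}

We claim that $|\mathcal A(u)|\leq m(u)$ for every hole $u<t$. Let $u$ be the first exception, and put $m=m(u)$. The sets $\mathcal A(v)$, for the parents $v$ of $u$, have size at most $m$, and their union has size at least $m$. So some of them have a union $H$ with $m\leq|H|<2m$. The set $H\cup\{u\}$ is connected by $m$-links, and by \eqref{range} its levels are at least $m-1$. Then \eqref{hall} shows that $u$ is bad, a contradiction. Given the claim, the same reasoning shows that $\mathcal A(u)$ is a cluster at $u$.
\end{proof}

To estimate the probability of a cluster, we locate it from a few of its points, as in the container method of Kleitman and Winston \cite{KW}.

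\begin{lem}\label{peierls}
If $m$ is large, $(m,s_m)$ is expanding and $u$ has level $m$, then
$$\P\{u\mbox{ is weak}\}\leq e^{-\mu\gamma m/8},\qquad\P\{u\mbox{ is bad}\}\leq e^{-\mu Am/8}.$$
\end{lem}

\begin{proof}
By \eqref{range}, we may let blue packets be born at all times in $\Z$. Write $S=S_{m,s_m}$, $k=\E|S|\geq\gamma m$ and $c(F)=\E|F-S|$. Then $\Pi_m(F)$ is Poisson with mean $\mu c(F)$. For finite $F$ put
$$W(F)=\{v\in\Z:\ \E|(v-S)\cap(F-S)|>k/2\}.$$
This set contains $F$ and increases with $F$. If $v\notin W(F)$, then $c(F\cup\{v\})\geq c(F)+k/2$. Also $\sum_v|(v-S)\cap(F-S)|=|S|\,|F-S|$, so
\begin{equation}\label{W}
|W(F)|\leq2Mm\,c(F)/k\leq\beta c(F).
\end{equation}

(a) Let $H$ be a cluster at $u$ with $j\leq c(H)<j+1$, where $j\geq1$ is an integer. Expansion gives $|H|\leq2j/A$. Order $H$ so that each element equals $u$, or is linked to $u$ or to an earlier element. Starting from $F=\emptyset$, go through $H$ and add an element to $F$ whenever it lies outside the current $W(F)$. Let $f_1,\ldots,f_n$ be the elements added, and $F_i=\{f_1,\ldots,f_i\}$. Since $nk/2\leq c(F_n)\leq2j$, we have
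\begin{equation}\label{container}
n\leq\min\{2m,4j/k\},\qquad H\subset W(F_n),\qquad|W(F_n)|\leq2\beta j.
\end{equation}
Each $f_i$ equals $u$ or is linked to a point of $\{u\}\cup W(F_{i-1})$.

(b) We describe $f_1,\ldots,f_n$ in turn, naming distinct blue packets on the way. If $f_i=u$, or if $f_i\in p[m+1]$ for a packet $p$ already named, we record only $f_i$. There are at most $1+2mM(m+1)$ such choices. Otherwise we name a new packet $p$ for which $p[m+1]$ meets $\{u\}\cup W(F_{i-1})$, and record $f_i\in p[m+1]$. By \eqref{W} and $c(F_{i-1})\leq2Mm^2$, the intensity of such packets is at most $\mu M(m+1)(1+2\beta Mm^2)$. Each of them offers at most $M(m+1)$ choices of $f_i$. Thus, when packets are weighted by their intensity, each step has total weight at most $m^5$ for large $m$.

(c) By the multivariate Mecke formula \cite{LP}, the expectation of a sum over tuples of distinct packets is obtained by integrating over the tuple with respect to the intensity, with the tuple added to the process. Adding packets can only increase $\Pi_m(H)$. So, by \eqref{po}, the event $\Pi_m(H)\leq|H|$ contributes a factor at most $e^{2j/A-\mu j/2}$ for each description and each $H$. By \eqref{container}, a description leaves at most $(e\beta A)^{2j/A}$ choices of $H$. Hence the probability of a cluster with $j\leq c(H)<j+1$ is at most
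$$2m^{20j/k}\,(e^2\beta A)^{2j/A}\,e^{-\mu j/2}\leq2e^{-\mu j/4}.$$
Here we used \eqref{const}, and $20(\log m)/k\leq\mu/8$ for large $m$. Every cluster has $c(H)\geq\gamma m$, and a cluster with $|H|\geq m$ has $c(H)\geq Am$. Summing over $j$ gives both bounds for large $m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmalg}]
Fix a large $m_0$, and then let $t$ be large. Put $D=\lceil\log t\rceil$, and let $m^*$ be the largest $m$ with $4^mD\leq t$.

\emph{Case 1: $(m,s_m)$ is not expanding for some $m\in[m_0,m^*]$.} Apply Lemmas \ref{structure} and \ref{survive} with $s=s_m$. We obtain
$$\frac{\mu y}{8}\geq\frac{\mu\,2^{3m/4}}{16}D,\qquad\frac{y^2}{8n^2Bs}\geq\frac{2^{m/2}}{32M^2m^2B^*}D.$$
Both exceed $(\ell+1)D$ because $m_0$ is large, and \eqref{alg} follows.

\emph{Case 2: $(m,s_m)$ is expanding for all $m\in[m_0,m^*]$.} Let $L=\lfloor\sqrt t\rfloor$ and $u_0=4^{m_0}D$. Consider the time origins $a=iL$, $0\leq i\leq L/2$, all of which are at most $t/2$. For each origin, define levels, weak slots and bad slots with time measured from $a$.

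(a) Let $G_a$ be the event that $[a,a+u_0)$ is saturated, and that each bad slot in $[a+u_0,a+L)$ is saturated as an interval of length one. The number $Y$ of these bad slots depends only on the blue packets. By Lemma \ref{peierls} and \eqref{const},
$$\E Y\leq D\sum_{m\geq m_0}4^{m+1}4^{-9m}.$$
Jensen's inequality gives
$$\P(G_a)=\pi_{u_0}\E[\pi_1^Y]\geq\pi_{u_0}\pi_1^{\E Y}\geq e^{-D/10}e^{-D/10}\geq t^{-1/4}.$$
The second factor is bounded by the choice of $m_0$, and then the first by Lemma \ref{sat}. By \eqref{range}, $G_a$ depends only on the packets born in $[a,a+L)$, so these events are independent. The probability that none occurs is at most $\exp(-t^{1/4}/3)$.

(b) A slot in $[a+L,t)$ has level $m$ with $4^m>L/(4D)\geq t^{1/3}$. By Lemma \ref{peierls} and \eqref{const}, it is bad with probability at most $t^{-\ell-2}$. Hence, outside an event of probability $t^{-\ell-1/2}$, no origin $a$ has a bad slot in $[a+L,t)$.

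(c) Each slot in $[a+u_0,t)$ is weak with probability at most $\mu/20$. These events are independent within each residue class modulo $R_{m^*}+1$, which is at most $t^{2/3}$. Apply Hoeffding's inequality in each class. Outside an event of probability $\exp(-t^{1/4})$, every origin then has at most $\mu t/10$ weak slots before $t$, and at least $\mu t/3$ packets are born in $[t/2,t)$.

Outside the exceptional events of (a)--(c), choose $a$ such that $G_a$ occurs. Lemma \ref{ancestors}, applied from the origin $a$, shows that $[a,t)$ contains at most $\mu t/10$ holes. Therefore $Q_t\geq\mu t/5>\ell\log t$. The exceptional events have total probability at most $t^{-\ell}$, and they do not involve the initial state. This proves \eqref{alg}. The remaining assertions follow because $\ell$ is arbitrary.
\end{proof}

\section{Applications}\label{secapp}

We now apply Theorem \ref{thmgeo} to two standard families of protocols. No monotonicity or growth condition is imposed on their parameters.

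\subsection{Backoff protocols}

\begin{exm}\label{backoff}
Let $p_0,p_1,\ldots\in(0,1]$. A packet which has failed $j$ times transmits in each slot with probability $p_j$. Thus $T_0+1,\,T_1-T_0,\,T_2-T_1,\ldots$ are independent geometric variables with means $W_j=1/p_j$. Binary exponential backoff is the case $p_j=2^{-j}$.
\end{exm}

\begin{thm}\label{thmback}
For every backoff protocol and every $\lambda>0$, the conclusions of Theorem \ref{thmgeo} hold. In particular, the chain is geometrically transient, $N_t/t\rightarrow0$ a.s., and the protocol has capacity $0$.
\end{thm}

\begin{proof}
Put $\Sigma_j=W_0+\cdots+W_j$, so that $\E T_j<\Sigma_j$. Suppose first that $W_j/\Sigma_{j-1}\rightarrow0$. Then $\log\Sigma_j=o(j)$. For any $K$ and $j=\lceil K\log t\rceil$, Markov's inequality gives $\P\{T_j\leq t\}\geq1/2$ when $t$ is large. So the protocol is fast.

Otherwise there is $\varepsilon>0$ with $W_j\geq\varepsilon\Sigma_{j-1}$ for infinitely many $j$, and $W_j\rightarrow\infty$ along these indices. Take $r=2$ and $L=\lceil2W_j/\varepsilon\rceil$. The event $\{T_{j-1}<L\leq T_j\}$ is determined by $\T\cap[0,L)$ and has probability at least $(1-p_j)^L/2$. On this event,
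$$\P\{\sigma_L=n\mid\T\cap[0,L)\}\geq p_j(1-p_j)^{2L},\qquad L\leq n<3L.$$
Since $p_j\rightarrow0$ and $p_jL\rightarrow2/\varepsilon$ along our indices, the protocol is spread out.
\end{proof}

\subsection{Window protocols}

\begin{exm}
Let $W_0,W_1,\ldots$ be positive integers, and $\Sigma_j=W_0+\cdots+W_j$. The attempt $T_0$ is uniform on $[0,W_0)$. Given the earlier attempts, $T_j$ is uniform on a window of $W_j$ consecutive slots. In one version of the protocol the window starts at $T_{j-1}+1$, and in the other it starts at $\Sigma_{j-1}$.
\end{exm}

\begin{thm}
For every window protocol and every $\lambda>0$, the conclusions of Theorem \ref{thmgeo} hold.
\end{thm}

\begin{proof}
In both versions $T_j<\Sigma_j$. If $W_j/\Sigma_{j-1}\rightarrow0$, the protocol is fast, as above. Otherwise take $\varepsilon>0$ and arbitrarily large $j$ with $W_j\geq\varepsilon\Sigma_{j-1}$, and put $L=\lfloor W_j/3\rfloor\geq W_j/4$. The $j$-th window contains $[(r-1)L,(r+1)L)$ for some $r$ with $2\leq r\leq r_0:=4(1+1/\varepsilon)$. For one value of $r$ this has probability at least $1/r_0$, and we may take the same $r$ for infinitely many $j$.

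Given such a window, $T_j\geq s=(r-1)L$ with probability at least $1/2$. In that case $\T\cap[0,s)=\{T_0,\ldots,T_{j-1}\}$, and $\sigma_s$ takes each value in $[s,s+2L)$ with conditional probability at least $1/W_j\geq1/(4L)$. So the protocol is spread out.
\end{proof}

\begin{thebibliography}{99}
\bibitem{A} D. J. Aldous, Ultimate instability of exponential back-off protocol for acknowledgment-based transmission control of random access communication channels, IEEE Trans. Inform. Theory 33 (1987), 219--223.
\bibitem{F} A. Fish, Extensions of Schreiber's theorem on discrete approximate subgroups in $\mathbb R^d$, J. \'Ec. polytech. Math. 6 (2019), 149--162.
\bibitem{GJKP} L. A. Goldberg, M. Jerrum, S. Kannan and M. Paterson, A bound on the capacity of backoff and acknowledgment-based protocols, SIAM J. Comput. 33 (2004), 313--331.
\bibitem{GL1} L. A. Goldberg and J. Lapinskas, Instability of backoff protocols with arbitrary arrival rates, arXiv:2203.17144.
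\bibitem{GL2} L. A. Goldberg and J. Lapinskas, The instability of all backoff protocols, arXiv:2602.21315.
\bibitem{K} F. P. Kelly, Stochastic models of computer communication systems, J. Roy. Statist. Soc. Ser. B 47 (1985), 379--395.
\bibitem{KM} F. P. Kelly and I. M. MacPhee, The number of packets transmitted by collision detect random access schemes, Ann. Probab. 15 (1987), 1557--1568.
\bibitem{KW} D. J. Kleitman and K. J. Winston, On the number of graphs without 4-cycles, Discrete Math. 41 (1982), 167--172.
\bibitem{LP} G. Last and M. Penrose, Lectures on the Poisson Process, Cambridge University Press, 2017.
\bibitem{MS} Y.-H. Mao and Y.-H. Song, On geometric and algebraic transience for discrete-time Markov chains, Stochastic Process. Appl. 124 (2014), 1648--1678.
\bibitem{M} C. McDiarmid, On the method of bounded differences, in: Surveys in Combinatorics, Cambridge University Press, 1989, 148--188.
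\bibitem{S} R. H. Schonmann, On the behavior of some cellular automata related to bootstrap percolation, Ann. Probab. 20 (1992), 174--193.
\bibitem{TV} T. Tao and V. Vu, Additive Combinatorics, Cambridge University Press, 2006.
\end{thebibliography}

\end{document}
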